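\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title{Asymptotic stability of ground states for nonlinear Schr\"odinger equations with radial potentials without the Fermi golden rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract }
We prove that every ground state of $i\partial_tu+\Delta u-V(x)u-|u|^{p-1}u=0$ in $\R^3$ is asymptotically stable under radial perturbations in $H^1$. This holds for every radial $V\in C_c^\infty$ and for all $3<p<5$ outside a countable set which does not depend on $V$. We assume no Fermi golden rule, no nonresonance condition and nothing about the linearized spectrum. The proof shows that an internal oscillation forces the solution to vanish far from the potential, and that such a zero always radiates.

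\noindent{\bf MR Subject Classification:} 35Q55, 35B40.

\section{Introduction}

We study the defocusing equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u-V(x)u-|u|^{p-1}u=0,\qquad u(0)=u_0\in H^1(\R^3),
\end{equation}
where $V$ is real and $3<p<5$. These powers are mass-supercritical and energy-subcritical. The flow conserves $\|u\|_2$ and
$$E(u)=\int|\nabla u|^2+V|u|^2+\frac2{p+1}|u|^{p+1}\,dx .$$
Put $H=-\Delta+V$ and $\omega_*=-\inf\sigma(H)$. For $0<\omega<\omega_*$ the equation $Hq+q^p+\omega q=0$ has a unique positive solution $q_\omega\in H^1$. The standing waves $e^{i(\omega t+\theta)}q_\omega$ are the ground states.

Such equations describe a condensate in a trap of finite depth, or light held by a defect. One expects a disturbed condensate to emit its excess as radiation and relax to a ground state. Our aim is to prove this for every radial trap.

When $H$ has no eigenvalues, small solutions scatter. For $V=0$ this goes back to Strauss \cite{St}. Cuccagna, Georgiev and Visciglia \cite{CGV} treated potentials on the line. Li and Zhao \cite{LZ} considered the short-range powers in dimensions $d\ge3$, for potentials of small Kato norm with purely continuous spectrum. When $H$ has exactly one eigenvalue, small solutions split into a ground state and radiation; see Soffer and Weinstein \cite{SW1}, Gustafson, Nakanishi and Tsai \cite{GNT}, and also \cite{N,MMS}.

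Deeper wells are much harder. The linearization at $q_\omega$ may then have many internal modes, that is, localized time-periodic solutions. A mode can decay only by coupling nonlinearly to the continuous spectrum, possibly at very high order. The Fermi golden rule is the hypothesis that the leading coupling coefficients do not vanish. It originates in Sigal \cite{Si} and Buslaev and Perelman \cite{BP}, and it is assumed in \cite{TY,SW2,GS,Cu,CM}, together with nonresonance conditions and smoothness of the nonlinearity. It has been obtained for generic nonlinearities \cite{BC} and checked for particular equations, as in Martel \cite{Ma}. Without spectral hypotheses, Tao \cite{T1,T2} and Soffer and Wu \cite{SWu} proved in high dimensions that solutions split into radiation and a localized part, but this part is not identified. To our knowledge, no earlier result proves the decay of the internal modes for every potential.

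Our only assumption on the potential is the following.

\noindent{\bf Potential Hypothesis}\\
$V\in C_c^\infty(\R^3)$ is real and radial, and $\omega_*>0$.

\begin{Theorem}\label{main}
There is a countable set $\mathcal E\subset(3,5)$, independent of $V$, with the following property. Let $p\in(3,5)\setminus\mathcal E$, let $V$ satisfy the Potential Hypothesis, and let $0<\omega_0<\omega_*$. If $u_0$ is radial and $\|u_0-q_{\omega_0}\|_{H^1}$ is small enough, then there are $\omega_+\in(0,\omega_*)$, $u_+\in H^1$ and a real function $\theta(t)$ such that
$$\lim_{t\to\infty}\big\|u(t)-e^{i\theta(t)}q_{\omega_+}-e^{it\Delta}u_+\big\|_{\dot H^1\cap L^s}=0,\qquad 2<s\le6 .$$
\end{Theorem}

We call a bounded continuous function $v:\R\to H^1$ \emph{nonradiating} if $e^{-it\Delta}v(t)\rightharpoonup0$ as $t\to\pm\infty$. Theorem \ref{main} follows from a Liouville theorem, which in particular excludes radial breathers near a ground state.

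\begin{Theorem}\label{liou}
Let $p,V,\omega_0$ be as in Theorem \ref{main}. Every radial nonradiating solution of \eqref{nls} for which $\sup_t\inf_\theta\|u(t)-e^{i\theta}q_{\omega_0}\|_{H^1}$ is small enough is a ground state.
\end{Theorem}

\begin{remark}
The ground state need not be small. Any number of internal modes, resonances among their frequencies, and threshold resonances are allowed.
\end{remark}

\begin{remark}
The set $\mathcal E$ consists of the rationals and the zeros of the analytic functions $c_m(p)$ of Lemma \ref{const}. We do not verify that any particular exponent lies outside $\mathcal E$. We obtain no rate of convergence, and we do not prove that the remainder tends to zero in $L^2$.
\end{remark}

The reduction to a Liouville theorem follows the scheme of Martel and Merle \cite{MM} and uses the double Duhamel argument of \cite{T1}. Nonradiating solutions were classified for point nonlinearities, by other means, in \cite{KK}. The proof of Theorem \ref{liou} computes no Fermi golden rule coefficient and rests on three observations. First, the defocusing sign forces every internal mode to decay more slowly in space than the ground state. The perturbation therefore overtakes the ground state at some large radius, where the solution is almost linear and has a zero. Second, $|u|^{p-1}u$ is singular at this zero and emits high frequency waves, whose amplitude is bounded below however degenerate the zero is. This is analogous to the fact that corners always scatter \cite{BPS}. Third, there are too few other zeros to absorb these waves, because a narrow beam can be chosen to avoid them.

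Section \ref{s2} contains resolvent estimates for nonradiating functions. In Section \ref{s3} we find the zero. In Section \ref{s4} we show that it radiates and prove both theorems.

\vskip 0.2in
{\bf Notation and Preliminaries }
Let $f(z)=|z|^{p-1}z$ and $D_t=i\partial_t$, so that $e^{-i\lambda t}$ has frequency $\lambda$. The \emph{spectrum} of a function is the support of its Fourier transform in $t$. For dyadic $\Lambda\ge2$, $\Pi_\Lambda$ is a smooth projection to $|\lambda|\sim\Lambda$, and $\Pi_1$ projects to $|\lambda|\lesssim1$. The operators $\Pi_{\le\Lambda}$ and $\Pi_{>\Lambda}$ have their usual meaning. The \emph{norm} of a multiplier in $t$ is the $L^1$ norm of its kernel. We write $\|g(r)\|=\sup_t|g(t,r)|$ and $g^*(t,x)=\overline{g(\bar t,\bar x)}$.

Equation \eqref{nls} is globally well posed in $H^1$, with uniqueness in $L^\infty_{loc}H^1$ \cite{Caz}. For a radial solution, $\psi=ru$ satisfies $|\psi|\lesssim\min(\sqrt r,1)\|u\|_{H^1}$ and
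\begin{equation}\label{psi}
i\psi_t+\psi_{rr}=F(\psi):=V\psi+r^{1-p}f(\psi),\qquad \psi(t,0)=0 .
\end{equation}

\begin{Proposition}[Ground states, see \cite{RW,Caz}]\label{gs}
The function $q=q_\omega$ is radial and smooth in $(x,\omega)$, and $Q=rq$ satisfies $Q\sim\min(r,1)e^{-\sqrt\omega r}$ and $Q'/Q\to-\sqrt\omega$ as $r\to\infty$. The operator $L_-=H+\omega+q^{p-1}$ is nonnegative with kernel spanned by $q$, and $L_+=L_-+(p-1)q^{p-1}$ is positive. Moreover $\frac d{d\omega}E(q_\omega)=2\omega\langle L_+^{-1}q,q\rangle>0$, and $q_\omega$ is orbitally stable in $H^1$.
\end{Proposition}
Stability holds because $q_\omega$ is, up to a phase, the unique minimizer of $E+\omega\|\cdot\|_2^2$, and minimizing sequences are precompact.

\begin{Proposition}[Composition estimate, \cite{Me}]\label{meyer}
If $G\in C_c^\infty(\mathbb C)$, $\|g\|_{L^\infty(\R)}\le2$ and $\Lambda\ge2$, then for every $M$,
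$$\|\Pi_\Lambda G(g)\|_\infty\le C_M\sum_{\Lambda'\ge1}\min\big(1,(\Lambda'/\Lambda)^M\big)\|\Pi_{\Lambda'}g\|_\infty .$$
\end{Proposition}

\section{Resolvent estimates}\label{s2}

Let $v$ be radial and nonradiating. Put $w=rv$ and $S=iw_t+w_{rr}$, and assume $\int_0^\infty(\sqrt r+r)\|S(r)\|dr<\infty$. Duhamel's formula holds from $t=-\infty$ and from $t=+\infty$. The Dirichlet propagator on the half-line has kernel $O(\min(|t|^{-1/2},rr'|t|^{-3/2}))$, whose $L^1_t$ norm is $O(\sqrt{rr'})$. Hence both formulas converge absolutely.

Let $A$ be the multiplier $\sqrt{-\lambda}$ for $\lambda\le0$ and $-i\sqrt\lambda$ for $\lambda\ge0$. With $r_<=\min(r,r')$ and $r_>=\max(r,r')$, the first formula reads
\begin{equation}\label{ret}
w(r)=-\int_0^\infty A^{-1}\sinh(r_<A)e^{-r_>A}S(r')\,dr' .
\end{equation}
The second is the same with $\bar A$. Subtracting gives $\int\sin(\sqrt\lambda r')S\,dr'=0$ for $\lambda>0$. Thus, after any smooth cutoff to positive frequencies,
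\begin{equation}\label{volt}
w(r)=\int_r^\infty\frac{\sin\sqrt\lambda(r'-r)}{\sqrt\lambda}S(r')\,dr' .
\end{equation}
Fix a smooth $\vartheta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\vartheta_L=\vartheta(L^2D_t)$.

\begin{Lemma}[Resolvent estimate]\label{res}
For $\Lambda=k^2\ge2$ and $0<\gamma\le\frac12$,
\begin{equation}\label{K1}
\|\Pi_\Lambda w(r)\|\lesssim k^{-\gamma}r^{\frac12-\gamma}\int_0^\infty\sqrt{r'}\min\big(1,e^{-k(r-r')/4}\big)\|\Pi_\Lambda S(r')\|\,dr'.
\end{equation}
For $\rho\ge0$ and $0<x\le L$, the multiplier $\partial_x^je^{-xA}\vartheta_L$ has norm $O(x^{-j}\log(2L/x))$, and
\begin{equation}\label{K2}
\|w(\rho+x)-e^{-xA}\vartheta_Lw(\rho)\|\lesssim\log\frac{2L}x\int_\rho^\infty(r'-\rho)\|S(r')\|\,dr'.
\end{equation}
In particular, taking $L=x$,
\begin{equation}\label{K3}
\sup_{r\ge\rho}\|w(r)\|\lesssim\|w(\rho)\|+\int_\rho^\infty(r'-\rho)\|S(r')\|\,dr'.
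\end{equation}
\end{Lemma}
\begin{proof}
A symbol $m$ supported in $|\lambda|\sim k^2$ has norm $\lesssim\|m\|_\infty^{1/2}(\|m\|_\infty+k^2\|m'\|_\infty)^{1/2}$. This gives the following norms for the dyadic pieces of the kernels:
\begin{align*}
&\min(r_<,k^{-1})e^{-k|r-r'|/4}&&\text{for \eqref{ret} on }\lambda\sim-k^2,\\
&r_<\langle kr_>\rangle^{1/2}&&\text{for \eqref{ret} on }\lambda\sim k^2,\text{ if }kr_<\le1,\\
&\min\big(r'-r,\sqrt{(r'-r)/k}\big)&&\text{for \eqref{volt} on }\lambda\sim k^2 .
\end{align*}
For \eqref{K1}, use the first bound on negative frequencies. On positive frequencies use the second if $kr\le1$ and the third otherwise.

Now put $x'=r'-\rho$. By \eqref{ret}, $w(\rho+x)-e^{-xA}w(\rho)$ is given by the integral in \eqref{ret} over $r'>\rho$, with $r,r'$ replaced by $x,x'$ in the kernel. Use this on the support of $\vartheta_L$, and \eqref{volt} on the other frequencies. The part $|\lambda|\lesssim L^{-2}$ has norm $O(x')$: for $x'\ge x$ by the bound $\sqrt{xx'}$, and for $x'\le x$ by scaling. Each dyadic piece with $L^{-1}\le k\le x^{-1}$ has norm $O(x')$. The pieces with $k\ge x^{-1}$ sum to $O(x')$ by the first and third bounds. This proves \eqref{K2}. The same decomposition bounds $\partial_x^je^{-xA}\vartheta_L$.
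\end{proof}

\begin{Lemma}[Regularity]\label{reg}
Radial nonradiating solutions of \eqref{nls} satisfy $|\psi|\lesssim\min(r,1)$ and $|\psi_t|+|\psi_{rr}|\lesssim1$, with constants depending only on a bound for $u$ in $L^\infty H^1$.
\end{Lemma}
\begin{proof}
Take $0<\gamma<\min(\frac12,\frac{5-p}2)$ and $\|g\|_*=\sup_r\|g(r)\|\min(r,1)^{\gamma-1/2}$. The bound $|\psi|\lesssim\min(\sqrt r,1)$ gives
$$\int\sqrt r\,\|F(\psi(\cdot+\tau,r))-F(\psi(\cdot,r))\|\,dr\lesssim\|\psi(\cdot+\tau)-\psi\|_* .$$
By \eqref{K1}, if $\|\Pi_\Lambda\psi\|_*\lesssim\Lambda^{-s}$ with $0<s<1$, then $\|\Pi_\Lambda\psi\|_*\lesssim\Lambda^{-s-\gamma/2}$. Since \eqref{K1} gives $s=\gamma/2$ directly, finitely many steps bound $\psi_t$. By \eqref{psi}, a bound $|\psi|\lesssim r^\alpha$ near $0$ then improves to $|\psi|\lesssim r+r^{\alpha+(5-p)/2}$, up to an arbitrarily small loss. Hence $|\psi|\lesssim r$, and \eqref{psi} bounds $\psi_{rr}$.
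\end{proof}

Fix $0<\sigma<\min(\frac12,p-3,\frac{5-p}2)$, and for radial $G$ put
$$\|G\|_{\mathcal Y}=\sum_\pm\big\||x|^{\frac12\pm\sigma}\nabla G\big\|_1,\qquad I_\tau(G,G')=\langle e^{i\tau\Delta}\nabla G,\nabla G'\rangle .$$
For radial $u$ bounded in $H^1$, the functions $|x|^{1/2\pm\sigma}|u|^{p-1}$ are dominated by a fixed element of $L^2$. Hence $Vu+f(u)$ is bounded in $L^1\cap\mathcal Y$.

\begin{Lemma}[Double Duhamel formula]\label{dd}
We have $|I_\tau(G,G')|\lesssim\min_\pm|\tau|^{-2\pm\sigma}\|G\|_{\mathcal Y}\|G'\|_{\mathcal Y}$. If $v\in C(\R;H^1)$ is radial and $iv_t+\Delta v=G\in L^\infty(L^1\cap\mathcal Y)$, then
\begin{equation}\label{ddf}
\big\langle v(0)-e^{iT\Delta}v(-T),\,v(0)-e^{-iT'\Delta}v(T')\big\rangle_{\dot H^1}=-\int_{-T}^0\!\int_0^{T'}\!I_{s'-s}(G(s),G(s'))\,ds'ds .
\end{equation}
If $v$ is nonradiating, this holds with $T=T'=\infty$ and left side $\|\nabla v(0)\|_2^2$.
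\end{Lemma}
\begin{proof}
Since $\nabla G$ is odd, only the odd part of the kernel of $e^{i\tau\Delta}$ contributes. It is $O(|\tau|^{-3/2}\min(1,|x||y|/|\tau|))$, also for complex $\tau$ with $\im\tau\le0$. This gives the bound. Formula \eqref{ddf} holds by Fubini's theorem after applying $e^{\varepsilon\Delta}$, and we let $\varepsilon\to0$ by dominated convergence. For the last claim let $T'\to\infty$ and then $T\to\infty$.
\end{proof}

\section{The formation of a zero}\label{s3}

We prove Theorem \ref{liou} by contradiction. Let $u=u_n$ be radial nonradiating solutions, none of them a ground state, with $\sup_t\inf_\theta\|u-e^{i\theta}q_{\omega_0}\|_{H^1}\to0$. We drop the index and pass to subsequences freely. The symbol $o(1)$ refers to $n\to\infty$.

Choose $\omega\to\omega_0$ with $E(q_\omega)=E(u)$. Put $q=q_\omega$, $Q=rq$ and $\kappa=\sqrt\omega$; we keep these letters for their limits. Define
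$$\theta(t)=\arg\langle u(t),q\rangle,\qquad w=\psi-e^{i\theta}Q,\qquad\delta=\sup_{t,r}|w| .$$
Then $0<\delta\to0$, and $w/r$ is nonradiating, with
$$S=iw_t+w_{rr}=F(\psi)-F(e^{i\theta}Q)+(\theta'-\omega)e^{i\theta}Q .$$

\subsection{The tail of the perturbation}

\begin{Lemma}\label{basic}
We have
$$|\theta'-\omega|\lesssim\delta,\quad\|S(r)\|\lesssim\delta\langle r\rangle^{1-p},\quad|w_r|\lesssim\delta^{3/4},\quad\Big|\int_0^\infty wQ\,dr\Big|\lesssim\delta^{3/2}.$$
\end{Lemma}
\begin{proof}
Pairing \eqref{nls} with $q$ gives
$$\omega-\theta'=\re\frac{\langle(|u|^{p-1}-q^{p-1})u,q\rangle}{\langle u,q\rangle}.$$
With Lemma \ref{reg}, this yields the first two bounds, as well as $|\theta''|\lesssim1$ and $\|S_t(r)\|\lesssim\langle r\rangle^{1-p}$. By \eqref{K1}, $\|\Pi_\Lambda w\|\lesssim\Lambda^{-1/4}\min(\delta,\Lambda^{-1})$. The equation and interpolation in $r$ give $\|\Pi_\Lambda w_r\|\lesssim\Lambda^{1/4}\min(\delta,\Lambda^{-1})$. Summing proves the third bound.

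For $v=w/r$ we have $|\nabla(S/r)|\lesssim(|V|+|u|^{p-1})|\nabla v|+\delta r^{-1}e^{-\kappa r/2}$. Splitting at a large fixed radius, Lemma \ref{dd} gives
$$\sup_t\|\nabla v\|_2\le C\delta^{3/4}+\tfrac12\sup_t\|\nabla v\|_2 .$$
Hence $0=E(u)-E(q)=-2\omega\re\langle e^{-i\theta}v,q\rangle+O(\delta^{3/2})$. The imaginary part of this pairing vanishes by the choice of $\theta$.
\end{proof}

Let $R\in(0,\infty]$ be the first radius at which $\|w(r)\|=Q(r)/2$. By Lemma \ref{basic}, $R\to\infty$. For $r\le R$,
\begin{equation}\label{inner}
\tfrac12Q\le|\psi|\le\tfrac32Q,\qquad\|S(r)\|\lesssim\delta e^{-\kappa r}.
\end{equation}

\begin{Lemma}\label{tail}
There is $c\in(0,\kappa)$ such that $\delta\le e^{-cR}$. In particular $R<\infty$.
\end{Lemma}
\begin{proof}
Otherwise $\delta e^{cR}\to\infty$ for every $c>0$.

{\bf Step 1.} The limit equation. By \eqref{K3} and Lemma \ref{basic}, $|w|\gtrsim\delta$ at some point with $r\lesssim1$. Translate this point to $t=0$. By \eqref{K1} and the equation, $e^{-i\theta}w/\delta$ converges locally uniformly to a bounded function $\xi\ne0$. With $W=\frac{p-1}2q^{p-1}$ and $L_\pm$ acting on $ru$, it satisfies
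$$i\xi_t=L_-\xi+W(\xi+\bar\xi)+\gamma(t)Q,\qquad\xi(t,0)=0,\qquad\int\xi Q\,dr=0,$$
where $\gamma$ is real and bounded. Then $\tilde\xi=\xi+iQ\int_0^t\gamma$ solves the same equation with $\gamma=0$. For $\varphi\in C_c^\infty(0,\infty)$, the bounded functions $\xi_1=\varphi(D_t)\tilde\xi$ and $\xi_2=\varphi(D_t)\bar{\tilde\xi}$ solve, with $\lambda=D_t$,
\begin{equation}\label{sys}
(L_--\lambda)\xi_1+W(\xi_1+\xi_2)=0,\qquad(L_-+\lambda)\xi_2+W(\xi_1+\xi_2)=0 .
\end{equation}

{\bf Step 2.} Fast decay. Let $g=\varphi(D_t+\omega)w$. On its spectrum, the multipliers $\cosh(xA)$ and $A^{-1}\sinh(xA)$ have norm $O(e^{(\kappa-c)|x|})$ for some $c>0$. For finite $R'\le R$, \eqref{inner} and the equation give $\|g(R')\|+\|g_r(R')\|\lesssim e^{-\kappa R'}$. Solving inward from $R'$,
$$\|g(r)\|+\|g_r(r)\|\lesssim e^{-cR'}e^{-(\kappa-c)r}+\delta e^{-\kappa r}.$$
Let $R'\to R$, divide by $\delta$ and pass to the limit. We find that $\xi_1$ and $\partial_r\xi_1$ are $O(e^{-\kappa r})$.

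{\bf Step 3.} No mode decays so fast. Regard \eqref{sys} as a system of ordinary differential equations with a parameter $\lambda>0$. Since $W=O(e^{-(p-1)\kappa r})$ and $p>3$, iteration near $r=\infty$ gives three independent solutions, locally smooth in $\lambda$. One of them, $J$, has $J_2\sim e^{-\sqrt{\omega+\lambda}r}$ and $J_1=O(WJ_2)$. The other two have first component $O(e^{(\kappa-c)r})$ and exponentially decaying second component.

Wronskians are constant in $r$. Letting $r\to\infty$ shows that $J$ and, by Step 2, $(\xi_1,\xi_2)$ have zero Wronskian with all three solutions. The solution space is four-dimensional, so the Fourier transform in $t$ of $(\xi_1,\xi_2)$ is $J$ times a distribution in $\lambda$.

We claim that $J(0)\ne0$. The functions $\alpha=(J_2+J_1)/Q$ and $\beta=(J_2-J_1)/Q$ satisfy
$$(Q^2\alpha')'=Q^2(2W\alpha+\lambda\beta),\qquad(Q^2\beta')'=\lambda Q^2\alpha .$$
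For large $r$ both are positive and decreasing. Since $W\ge0$, this persists as $r$ decreases, and $Q^2\beta'$ becomes more negative. Its limit at $0$ is $-(J_2-J_1)(0)Q'(0)$, which proves the claim. The boundary condition now gives $\xi_1=\xi_2=0$.

Thus $\tilde\xi$ has spectrum in $\{0\}$ and is polynomial in $t$. Its projection orthogonal to $Q$ is the bounded function $\xi$, so $\xi$ does not depend on $t$. Then $L_-\im\xi=0$ and $L_+\re\xi=-\gamma Q$. Since $\xi\perp Q$, Proposition \ref{gs} gives $\xi=0$, a contradiction.
\end{proof}

\subsection{The exterior region}

Put $a=Q(R)\sim e^{-\kappa R}$. Apply \eqref{K3} to $\psi$ with $\rho=R$. Since $R^{3-p}\to0$, the nonlinear term can be absorbed, and
\begin{equation}\label{outer}
\|\psi(r)\|\lesssim a,\qquad\|F(\psi)(r)\|\lesssim a^pr^{1-p}\qquad(r\ge R-5).
\end{equation}

\begin{Lemma}\label{ext}
There is an entire solution of $iU_t+U_{xx}=0$ such that, for real $t$ and $-3\le x\le a^{-1}$,
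\begin{equation}\label{app}
|\psi(t,R+x)-aU(t,x)|\le a^{p-o(1)},\qquad|\partial_x^jU|\le a^{-o(1)}(4+x)^{-j}.
\end{equation}
The real time translates of $U$ are uniformly bounded on compact subsets of $\mathbb C^2$. Every limit $U_\infty$ of such translates as $n\to\infty$ is a unimodular multiple of $e^{-\kappa x+i\kappa^2t}(1+g)$. Here $\|g(0)\|\le\frac12$, $g$ has spectrum in $[\nu,\kappa^2]$, and
\begin{equation}\label{gb}
|g(t,x)|\le C(1+|x|)^Ce^{\nu\im t}\max\big(e^{\nu'\re x},e^{\kappa\re x}\big)\qquad(\im t\le0),
\end{equation}
with fixed $\nu,\nu'>0$. For at least one limit, $\|g(x)\|\to\infty$ as $x\to+\infty$.
\end{Lemma}
\begin{proof}
By \eqref{K1}, \eqref{inner} and \eqref{outer}, $\|\Pi_{>\Lambda_0}\psi(R-4)\|\lesssim a^p$ for a large fixed $\Lambda_0$. Set
$$aU(t,x)=e^{-(x+4)A}\vartheta_{2/a}\Pi_{\le\Lambda_0}\psi(R-4).$$
Lemma \ref{res} gives \eqref{app}. Thus $U$ is bounded on $\R\times[-3,1]$. Its spectrum is bounded, so Bernstein's inequality and the equation bound it on compact subsets of $\mathbb C^2$. Every limit has spectrum in $(-\infty,0]$ and satisfies $\partial_xU_\infty=-AU_\infty$.

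Let $\kappa_1=\kappa-c/2$, with $c$ from Lemma \ref{tail}, and let $\varphi\in C_c^\infty(-\infty,-\kappa_1^2)$. By \eqref{ret}, for $|r-R|\le3$,
$$\|\varphi(D_t)w(r)\|\lesssim\int e^{-\kappa_1|r-r'|}\|S(r')\|dr'\lesssim\delta e^{-\kappa_1R}+a^p=o(a).$$
Also $e^{i\theta}Q/a$ tends to a unimodular multiple of $e^{-\kappa x+i\kappa^2t}$. So the limit $G$ of $w/a$ has spectrum in $[-\kappa_1^2,0]$, and $G=e^{-xA}G(0)$. On this interval $e^{-xA}$ has norm at most $C(1+|x|)^C\max(1,e^{-\kappa_1\re x})$. Together with the Phragm\'en--Lindel\"of principle this gives \eqref{gb}, with $\nu=\kappa^2-\kappa_1^2$ and $\nu'=\kappa-\kappa_1$. It also gives $\|g(0)\|\lesssim(1+x)^Ce^{-\nu'x}\|g(x)\|$ for $x>0$. By the definition of $R$, $\|g(0)\|\le\frac12$, with equality for a suitable limit.
\end{proof}

\begin{Lemma}\label{zero}
(i) For large $n$, $U$ has a real zero $(t_0,x_0)$ with $0\le x_0\le C$.

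(ii) For every limit, the common zeros of $U_\infty$ and $U_\infty^*$ in $\mathbb C^2$ are isolated.
\end{Lemma}
\begin{proof}
(i) Suppose that $1+g(\cdot,x)$ has no zero in $\im t<0$. Then $h=\log(1+g)$ satisfies $\re h\le b:=\log(2+\|g(x)\|)$. The function $h/(2b-h)$ is bounded by $1$ and is $O(e^{\nu\im t})$ as $\im t\to-\infty$. Hence it is bounded by $e^{\nu\im t}$. So $|h|\le1$ on the line $\im t=-\nu^{-1}\log(2b+1)$. As $g$ has spectrum in $[\nu,\kappa^2]$, we get $\|g(x)\|\le e(2b+1)^{\kappa^2/\nu}$, which bounds $\|g(x)\|$ by a fixed constant. Therefore some limit has a zero with $\im t<0$ at some $x_1>0$.

By \eqref{gb}, there is $s_0$ such that no limit vanishes for $\im t\le-s_0$ and $0\le x\le x_1$. No limit vanishes for $\im t\le0$ and $x=0$, because $|g|\le\frac12$ there. Consider the strip $-s_0\le\im t\le0$. For large $n$, $U(\cdot,x_1)$ has a zero in the strip, $U(\cdot,0)$ has none, and no zero lies on its lower edge for $0\le x\le x_1$. By Rouch\'e's theorem and compactness, the zeros in the strip move uniformly continuously with $x$. Following one as $x$ decreases from $x_1$ to $0$, we reach the real axis.

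(ii) Suppose the common zeros contain a closed irreducible curve $\mathcal C$. At $(t,x)\in\mathcal C$, $U_\infty$ vanishes at both $(t,x)$ and $(\bar t,\bar x)$. So \eqref{gb} gives $\re x\ge-C\log(2+|x|)$ and $|\im t|\le C(1+|x|)$. For large $C'$, the function $\Phi=\re\sqrt{x+C'}$ is then harmonic on $\mathcal C$, and $x$ and $\im t$ are bounded on its sublevel sets. Fix $z\in\mathcal C$. For all small $\varepsilon>0$, $\Phi+\varepsilon\re t^2$ attains its minimum over $\mathcal C\cap\{\Phi\le\Phi(z)+1\}$ at a point where $\Phi<\Phi(z)+1$. By the minimum principle it is constant. Hence $x$ and $t$ are constant on $\mathcal C$, which is absurd.
\end{proof}

\subsection{The interior region}

\begin{Lemma}\label{bulk}
For every $M$ and all $r\le R$,
\begin{equation}\label{hf}
\|\Pi_{>\Lambda}\psi(r)\|\lesssim_M\Lambda^{-M}+a^p,\qquad\|\Pi_{>\Lambda}\psi(r)\|\lesssim_M(\Lambda^{-M}+a)Q(r).
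\end{equation}
Moreover, there are $c=c(M)>0$ and a radial function $\tilde u$ such that, for $r\le R-2$, $|u-\tilde u|\lesssim a^cq$ and $|\partial_{t,x}^\alpha\tilde u|\lesssim q$ for $|\alpha|\le M$.
\end{Lemma}
\begin{proof}
Put $e_\Lambda(r)=\Lambda^{-M}e^{-\kappa r}+a^p\Lambda^{-1/8}$. Let $B$ be the least constant with $\|\Pi_\Lambda\psi(r)\|\le Be_\Lambda(r)$ for all $\Lambda$ and $r\le R$. It is finite by Lemma \ref{reg}. By \eqref{inner}, $f(\psi)=Q^pG(\psi/Q)$ with a fixed $G\in C_c^\infty$. Proposition \ref{meyer} gives $\|\Pi_\Lambda F(\psi)(r)\|\lesssim Be^{-2\kappa r}e_\Lambda(r)$ for $r\le R$. For large $\Lambda$, \eqref{K1} and \eqref{outer} then give
$$\|\Pi_\Lambda\psi(r)\|\lesssim\Lambda^{-1/4}\big(Be_\Lambda(r)+a^p\big).$$
For bounded $\Lambda$ use $|\psi|\lesssim Q$. Hence $B\lesssim_M1$. Summation gives \eqref{hf}, where for $r\le1$ the second bound follows from the first by interpolation with $|\psi_{rr}|\lesssim1$.

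Let $u^\flat=\Pi_{\le a^{-\varepsilon}}u$, with $\varepsilon$ small depending on $M$. By \eqref{hf}, $|u-u^\flat|\lesssim aq$, and $|\partial_t^ju^\flat|\lesssim q$ for $j\le10M$. Applying the projection to \eqref{nls} gives
$$\Delta u^\flat=-i\partial_tu^\flat+Vu^\flat+f(u^\flat)+e,\qquad|\partial_t^je|\lesssim a^cq\quad(j\le5M).$$
Here $|u^\flat|\sim q$, so $f$ is smooth at the values taken by $u^\flat$. Apply interior estimates for $\Delta$ on small balls to this equation and its $t$-derivatives, and keep the terms of size $a^cq$ aside. Each step gains one $x$-derivative and uses one $t$-derivative. We find that each $\partial_t^ju^\flat$, $j\le M$, is locally the sum of a function of size $O(q)$ in $C^M_x$ and a function $O(a^cq)$. Let $\tilde u$ be a radial mollification of $u^\flat$ at scale $a^{c/2M}$, and decrease $c$.
\end{proof}

\section{Radiation from the zero and proof of Theorem \ref{main}}\label{s4}

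\subsection{Polynomial solutions}

We use the parabolic distance $|t|^{1/2}+|y|$. An \emph{$\ell$-cutoff} is a function supported in a parabolic box of size $\ell$ with $|\partial_t^i\partial_y^j\chi|\lesssim\ell^{-2i-j}$. The polynomial solutions of $iP_t+P_{yy}=0$ are spanned by
$$H_m=\partial_s^m\big|_{s=0}e^{sy+is^2t}.$$

\begin{Lemma}\label{sparse}
Let $P$ be a polynomial solution of degree at most $d$. There is a set of at most $C(d)$ \emph{bad points} in $\R^2$ with the following property. If $\chi$ is an $\ell$-cutoff whose box has distance at least $C(d)\ell$ from them, then for real $k$ and every $N$,
$$\Big|\iint\chi f(P)e^{ik^2t-iky}\,dt\,dy\Big|\lesssim_{d,N}\ell^3(|k|\ell)^{-N}\sup_{\rm box}|P|^p .$$
For $P=H_m$ the origin is the only possible bad point.
\end{Lemma}
\begin{proof}
The leading coefficient of $P$ in $y$ is constant. Outside a set $T\subset\mathbb C$ of at most $C(d)$ times, the distinct roots of $PP^*(t,\cdot)$ are locally analytic with constant multiplicities. The roots $X_i(t)$ of $P$ are then simple, because along a multiple root $P_{yy}$ would vanish to lower order than $P_t$. Declare bad the points $(\re\tau,\re y)$ with $\tau\in T$ and $P(\tau,y)=0$. For $H_m$, homogeneity gives $T\subset\{0\}$.

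If $P(t',\cdot)$ has no root within $\rho$ of $y$, then $|\partial_y^jP|\le(d/\rho)^j|P|$ at $(t',y)$. By Taylor's formula and the equation, $P(t,y)\ne0$ for $|t-t'|\le c\rho^2$. So the roots are H\"older continuous of order $\frac12$ in complex time, with a constant depending only on $d$.

Rescale to $\ell=1$; we may assume $|k|$ large. If no root lies within a large fixed distance of the box, then $f(P)$ is smooth there and we integrate by parts in $t$. Otherwise $T$ is far from the times of the box, since there is no bad point nearby. Then the $X_i$ are analytic on a disc containing these times, with bounded derivatives.

The roots are uniformly separated. Indeed, they obey Calogero's equations $\dot X_i=-2i\sum_{j\ne i}(X_i-X_j)^{-1}$ \cite{Cal}. If two roots are very close, there is a cluster of $m\ge2$ roots with small diameter and at a much larger distance from the others. If $X_1$ belongs to it, then summing over the cluster gives $\sum(X_i-X_1)\dot X_i\approx-im(m-1)$. This contradicts the bound on $\dot X_i$.

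After subdividing the box, we may therefore assume that $P=(y-X(t))B$, where $\log B$ has bounded derivatives. The function $Y=(X-X^*)/2i$ either vanishes identically or has no zero in the disc. It is algebraic of bounded degree, so in the second case $\arg Y$ has bounded oscillation. Hence $|Y^{(j)}|\lesssim|Y|$ on a smaller disc. In the variables $t$ and $z=y-\re X(t)$ we get
$$|\partial_t^jf(z-iY(t))|\lesssim|z-iY|^p .$$
The phase $k^2t-kz-k\re X(t)$ has $t$-derivative comparable to $k^2$. Integration by parts in $t$ finishes the proof.
\end{proof}

Fix an even $\eta\in C_c^\infty(\R)$ equal to $1$ near $0$, and put $\eta_\ell=\eta(t/\ell^2)\eta(y/\ell)$.

\begin{Lemma}\label{const}
For $m\ge2$ the limit
$$c_m(p)=\lim_{\ell\to\infty}\iint\eta_\ell\,|H_m|^{p-1}H_m\,e^{it-iy}\,dt\,dy$$
exists, is analytic in $\re p>0$, and does not vanish identically.
\end{Lemma}
\begin{proof}
The proof of Lemma \ref{sparse} is locally uniform in complex $p$. Applied to dyadic shells, it gives locally uniform convergence and hence analyticity. The derivative $c_m'(1)$ is the value at $(1,1)$ of the Fourier transform of $H_m\log|H_m|$, taken with kernel $e^{i\lambda t-i\xi y}$.

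Since Hermite polynomials have real simple roots, $H_m=y^\epsilon\prod_j(y^2+ib_jt)$ with $\epsilon\in\{0,1\}$ and $b_j>0$. The term $H_m\log|y|$ is polynomial in $t$ and does not contribute. For $\lambda>0$, the transform of $\log|y^2+ibt|$ is $-\pi^{3/2}\sqrt b\,\lambda^{-3/2}e^{-b\xi^2/4\lambda}$. Multiplication by $H_m$ corresponds to evaluating at $(\lambda,\xi)=(1+s^2,1+is)$ and applying $\partial_s^m$ at $s=0$. With $s=iz$, this value equals
$$-\pi^{3/2}\sqrt b\,e^{-b/4}(1-z^2)^{-3/2}\exp\frac{bz}{2(1+z)}=-\frac{\pi^{3/2}\sqrt b\,e^{-b/4}}{1-z^2}\sum_{j\ge0}{\rm He}_j\big(\sqrt{b/2}\big)^2\frac{z^j}{j!},$$
by Mehler's formula. The coefficient of $z^m$ is strictly negative for every $b>0$. Summing over the $b_j$ gives $c_m'(1)\ne0$.
\end{proof}

Let $\mathcal E$ be the set of $p\in(3,5)$ that are rational or are zeros of some $c_m$, $m\ge2$. It is countable. From now on $p\notin\mathcal E$.

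\subsection{A lower bound at the zero}

Translate time so that the zero of Lemma \ref{zero} has $t_0=0$. Put $r_0=R+x_0$ and $y=r-r_0$, and regard $U$ as a function of $(t,y)$. Call a sequence \emph{small} if it is $O(a^c)$ for some $c>0$, and \emph{moderate} if its modulus is $a^{o(1)}$. Along a subsequence, any sequence bounded by $a^{-o(1)}$ is one or the other. For example, $r_0\sim\log(1/a)$ is moderate.

Let $m\ge1$ be the first index for which $\partial_y^mU(0,0)$ is moderate, the earlier derivatives being small. It exists because $U_\infty(0,\cdot)\not\equiv0$.

If $m=1$, then $U=(y-X(t))B(t,y)$ in a complex neighborhood of moderate size. Here $X(0)=0$, $B(0,0)$ is moderate, and all derivatives of $X$ and $\log B$ are $O(a^{-o(1)})$. Put $Y(t)=\im X(t)$ for real $t$. Let $\mathcal R(t)$ be the resultant of the Weierstrass polynomials in $y$ of $U$ and $U^*$ near the limiting zero. It is analytic in a fixed disc, and $|\mathcal R|\lesssim|Y|$ for real $t$. By Lemma \ref{zero}(ii) its limit does not vanish identically. So there is a fixed $j$ with $\max_{|t|\le\tau}|Y|\gtrsim\tau^j$ for all small $\tau$ in the domain of $X$. By Taylor's formula, some derivative $Y^{(l)}(0)$ with $1\le l\le j$ is not small. Let $l$ be the first index for which it is moderate.

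Define
$$\mu=mp+3\ \text{ if }m\ge2,\qquad\mu=2l(p+1)+2\ \text{ if }m=1,$$
and
$$K=a^{-\varepsilon},\qquad\ell=K^{-1+1/(4\mu)},\qquad\mathcal I(k)=\iint\eta_\ell\,r^{1-p}f(U)\,e^{ik^2t-iky}\,dt\,dy .$$
The number $\varepsilon>0$ is fixed last. We take it so small that each of the finitely many small quantities which occur is below any power of $K^{-1}$ that we need.

\begin{Proposition}\label{low}
There is a moderate $\Gamma$ such that $\mathcal I(k)=\Gamma k^{-\mu}(1+o(1))$, uniformly for $K/2\le k\le3K$.
\end{Proposition}
\begin{proof}
Suppose $m\ge2$. On the support of $\eta_\ell$ we have $U=bH_m+O(\ell^{m+1})$ with $b$ moderate. Hence
$$\mathcal I(k)=r_0^{1-p}f(b)\iint\eta_\ell f(H_m)e^{ik^2t-iky}\,dt\,dy+O(\ell^{\mu+1}).$$
By scaling, the integral is $k^{-\mu}(c_m(p)+o(1))$. The error is $O(K^{-\mu-1/2})$.

Suppose $m=1$. Put $z=y-\re X(t)$ and $G(t,z)=\eta_\ell r^{1-p}f(B)e^{-iky}$. Then
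$$\mathcal I(k)=\iint f(z-iY)\,G\,e^{ik^2t}\,dz\,dt .$$
A $z$-derivative of $G$ costs $O(K)$ and a $t$-derivative costs $O(\ell^{-2})$. Also $|Y|K\le K^{1+o(1)}\ell^2\le1$.

Write $f(z-i)=\sum_{j<p+2}h_j(z)+\varrho(z)$. Here the $h_j$ are the homogeneous distributions of degree $p-j$ in the expansion at infinity. The remainder $\varrho$ is a distribution which is $O(|z|^{-2-c})$ at infinity, and
$$\langle\varrho,1\rangle=-i\ {\rm f.p.}\int(1+z^2)^{\frac{p-1}2}dz=-i\sqrt\pi\,\frac{\Gamma(-p/2)}{\Gamma((1-p)/2)}\ne0 .$$
Scaling gives
$$\int f(z-iY)G\,dz=\sum_jY^j\langle h_j,G\rangle+\langle\varrho,1\rangle\,Y|Y|^p\,G(t,0)+O\big(K^{1+o(1)}|Y|^{p+2}\big).$$
The first sum is smooth in $t$ at scale $\ell^2$. Its integral against $e^{ik^2t}$ is therefore smaller than any power of $K^{-1}$. In the second term,
$$Y=bt^l+O(K^{o(1)}\ell^{2l+2}),\qquad G(t,0)=\eta(t/\ell^2)\,G(0,0)\big(1+O(K^{1+o(1)}\ell^2)\big),$$
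with $b$ and $G(0,0)$ moderate. All the errors contribute $O(K^{1+o(1)}\ell^{\mu+2})=O(K^{-\mu-1/2})$. Finally,
$$\int\eta(t/\ell^2)\,t^l|t|^{lp}e^{ik^2t}dt=k^{-\mu}(c+o(1)),$$
where $c\ne0$ because $lp$ is not an integer.
\end{proof}

\subsection{An upper bound and proof of Theorem \ref{liou}}

Fix $b\in C_c^\infty(-1,1)$ with $b\ge0$ and $\int b=1$, and put $b_k(k')=K^{-1/4}b(K^{-1/4}(k'-k))$.

\begin{Proposition}\label{up}
There is $k\in[K,2K]$ such that $\big|\int b_k(k')\mathcal I(k')\,dk'\big|\lesssim K^{-\mu-1}$.
\end{Proposition}

This contradicts Proposition \ref{low}, and so proves Theorem \ref{liou}.

\begin{proof}
Call a quantity \emph{negligible} if it is $O(K^{-N})$, where $N$ is fixed and large in terms of $\mu$. The integers $M$ and $d$ below are large in terms of $N$, and $\varepsilon$ is chosen after them. Extend $\psi$ and $F(\psi)$ as odd functions of $r\in\R$. With $\tilde u$ from Lemma \ref{bulk}, let
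$$W_1=V+\tfrac{p+1}2|\tilde u|^{p-1},\qquad W_2=\tfrac{p-1}2|\tilde u|^{p-3}\tilde u^2,$$
cut off smoothly between $|r|=R-5$ and $|r|=R-4$. These even functions are bounded in $C^M(\R^2)$.

{\bf Step 1.} A beam through the potential. For $k\in[K,2K]$ and $|c_0|=1$ we construct $\zeta$ on $\R^2$ with three properties.
\begin{itemize}
\item[(a)] Its spectrum lies in $K^2/2\le|\lambda|\le8K^2$, and $\iint_{|r|\le R}|\zeta|\lesssim1$.
\item[(b)] The function $i\zeta_t+\zeta_{rr}-W_1\zeta-W_2\bar\zeta$ is negligible in $L^1(\R^2)$.
\item[(c)] For $\pm r\ge R-3$, $\zeta=\int b_\pm(k')e^{ik'y-ik'^2t}dk'$. Here $b_+=c_0b_k$, the $b_\pm$ are supported in $|k'-k|\le K^{1/3}$, and $|\partial^jb_\pm|\lesssim K^{-j/4}$.
\end{itemize}
Put $\phi=ky-k^2t$ and $s=t-y/2k$. In the variables $(s,r)$ let $\mathcal D=\partial_r-\partial_s/2k$. For $\zeta=e^{i\phi}\alpha+e^{-i\phi}\beta$, it suffices to solve
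\begin{align*}
2ik\alpha_r&=-\mathcal D^2\alpha+W_1\alpha+W_2\bar\beta,\\
2k^2\beta&=2i\beta_s-2ik\beta_r+\mathcal D^2\beta-W_1\beta-W_2\bar\alpha .
\end{align*}
Start from $\beta=0$ and the amplitude $\alpha_0$ of the free wave defined by $b_+$. For $|r|\le R$ it is a Schwartz function of $K^{5/4}s$, with bounded $r$-derivatives. Iterate, integrating the first equation from the right with $\alpha=\alpha_0$ for $r\ge R-4$. In this class of functions each step gains $RK^{-1/2}$ in the first equation and $K^{-3/4}$ in the second. After finitely many steps the error is negligible.

On $[3-R,4-R]$ we have $\beta=0$, and $\alpha$ solves $2ik\alpha_r+\mathcal D^2\alpha=0$ up to a negligible error. Take the Fourier transform in $s$, writing the frequency as $k'^2-k^2$. It is negligible for $|k'-k|\ge K^{1/3}/2$. The resulting ordinary differential equation has the solution $e^{-i(k'-k)^2y/2k}$ and a second one oscillating at frequency about $2k$. The bounds on the $r$-derivatives of $\alpha$ make the coefficient of the second negligible. So $\zeta$ agrees on this interval, up to a negligible error, with a free wave as in (c). Glue them with a cutoff. Finally project to the frequencies in (a). This changes $\zeta$ negligibly and leaves (c) unchanged.

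By (c), $\|\zeta(\cdot,r)\|_{L^1_t}\lesssim K^C|r|^{1/2}$ for $|r|\ge R-3$. Integration by parts in $k'$ shows that, for these $r$, $\zeta$ is negligible in $L^1_t$ outside the tube
$$\mathcal T_k=\big\{|y-2kt|\le K^{-1/5}+K^{2/5}|t|\big\}.$$

{\bf Step 2.} Testing the equation. Pair \eqref{psi} with $\zeta$ over $|r|\le\rho$. By \eqref{volt} and \eqref{outer}, the boundary terms are $O(\rho^{3-p})$ as $\rho\to\infty$. Put $\psi_1=\Pi_{\le K}\psi$ and $h=\psi-\psi_1$. By (a),
$$\iint h\,\overline{(i\zeta_t+\zeta_{rr})}=\iint F(\psi)\bar\zeta .$$
Let $\chi$ be a smooth even cutoff equal to $1$ for $|r|\le R-2$ and to $0$ for $|r|\ge R-1$. Use \eqref{hf} with an exponent large in terms of $\varepsilon$. It gives $|h|\lesssim a^p$ and $|h|\lesssim a|Q|$ for $|r|\le R$. Hence
$$\chi F(\psi)=\chi F(\psi_1)+W_1h+W_2\bar h+O(a^{p+c}).$$
Since $|\psi_1|\sim|Q|$, we have $|\partial_t^jF(\psi_1)|\lesssim_jK^j$ for every $j$. So $\iint\chi F(\psi_1)\bar\zeta=O(a^{2p})$ by (a). The map $h\mapsto W_1h+W_2\bar h$ is symmetric for the real inner product. By (b), we conclude that
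\begin{equation}\label{test}
a^{-p}\re\iint(1-\chi)F(\psi)\bar\zeta\quad\text{is negligible.}
\end{equation}
The region $|r|\ge R+a^{-1}$ contributes negligibly by \eqref{outer}. In the remaining region \eqref{app} lets us replace $\psi$ by the odd extension of $aU$.

{\bf Step 3.} Avoiding the other zeros. Cover $-2\le x\le a^{-1}$ by $O(K^{1/100}\log(1/a))$ intervals, each of length $K^{-1/100}(4+x)$. Over such an interval and its mirror image, all the tubes lie in $|t|\lesssim(R+x)/K$. There, by \eqref{app}, $U$ differs negligibly from one Taylor polynomial of parabolic degree $d$. These polynomials solve the free equation. With their mirror images they have at most $K^{1/50}$ bad points in total.

A bad point with $|y|\ge K^{-1/10}$ can lie within distance $K^{-3/4}$ of $\mathcal T_k$ only for $k$ in a set of measure
$$O\big(K(K^{-1/5}|y|^{-1}+K^{-3/5})\big)=O(K^{9/10}).$$
Choose $k\in[K,2K]$ outside all these sets. This choice does not depend on $c_0$.

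On the part of the tube where $|y|\le K^{-1/20}$, use instead the Taylor polynomial of $U$ at the zero. It has boundedly many bad points and does not depend on $\varepsilon$. Along a subsequence, each of them is at a small distance or at least at a moderate distance from the origin. So each lies within $K^{-10}$ of the origin or farther than $K^{-1/100}$ from it.

Now split $1-\eta_\ell$ by a partition of unity into $c\ell$-cutoffs, with $c$ a small constant. Boxes that miss $\mathcal T_k$ contribute negligibly to \eqref{test} by Step 1. To every other box, Lemma \ref{sparse} applies for each plane wave in (c), with the smooth weight $(1-\chi)|r|^{1-p}$ included in the cutoff. Since $K\ell$ is a positive power of $K$, the bound can be made smaller than any power of $K^{-1}$. The sum over the boxes converges, because the tube has length $O(|r|)$ in time and $\int_1^\infty r^{2-p}dr<\infty$.

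Only the term with $\eta_\ell$ remains. Thus $\re\big(\bar c_0\int b_k\mathcal I\,dk'\big)$ is negligible, and we take $c_0=1$ and $c_0=i$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By orbital stability, $u$ stays as close to the orbit of $q_{\omega_0}$ as Theorem \ref{liou} requires. The function $G=Vu+f(u)$ is bounded in $L^1\cap\mathcal Y$. For Schwartz $\varphi$ we have $\langle G(s),e^{is\Delta}\varphi\rangle=O(\langle s\rangle^{-3/2})$. Hence $e^{-it\Delta}u(t)$ converges weakly in $H^1$ to some $u_+$. Put $v(t)=u(t)-e^{it\Delta}u_+$.

Let $t_n\to\infty$. Along a subsequence, $u(t_n+t)$ and $v(t_n+t)$ converge weakly in $H^1$, for every $t$, to a radial solution $u_\infty(t)$ that is as close to the orbit. Pass to the limit in Duhamel's formulas from time $0$ and from time $+\infty$, using the same integrable bound. This shows that $u_\infty$ is nonradiating. By Theorem \ref{liou}, $u_\infty(0)=e^{i\theta}q_\omega$ for some $\theta$ and $\omega$.

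Apply \eqref{ddf} to $v(t_n+\cdot)$ with $T=t_n$, and let $T'\to\infty$. Since $e^{-it\Delta}v(t)\rightharpoonup0$,
$$\|\nabla v(t_n)\|_2^2=-\int_{-t_n}^0\int_0^\infty I_{s'-s}\big(G(t_n+s),G(t_n+s')\big)\,ds'ds+o(1).$$
For fixed $s$, $|x|^{1/2}\nabla G(t_n+s)$ is a sum of products of a strongly and a weakly convergent sequence in $L^2$. So it converges weakly in $L^1$. The odd part of the kernel of $e^{i\tau\Delta}$, divided by $|x|^{1/2}|y|^{1/2}$, is bounded and continuous. Hence the integrand converges pointwise to the one for $u_\infty$. Lemma \ref{dd} and dominated convergence give $\|\nabla v(t_n)\|_2\to\|\nabla u_\infty(0)\|_2$.

Thus $v(t_n)\to e^{i\theta}q_\omega$ in $\dot H^1$. By the compactness of the radial Sobolev embedding, it also converges in $L^s$ for $2<s\le6$. The free wave tends to zero weakly in $H^1$ and strongly in $L^{p+1}$, so
$$E(u_0)=\|\nabla u_+\|_2^2+E(q_\omega).$$
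Since $E(q_\omega)$ is strictly increasing, $\omega=\omega_+$ does not depend on the sequence $t_n$. Therefore $\inf_\theta\|v(t)-e^{i\theta}q_{\omega_+}\|_{\dot H^1\cap L^s}\to0$, and we may take $\theta(t)=\arg\langle v(t),q_{\omega_+}\rangle$. \qed

\end{document}
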